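\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Rea}{Re}

\begin{document}

\title[Half-delocalization and the three-lines theorem]
{Half-delocalization of eigenfunctions from the three-lines theorem}
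\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the lower bound of Anantharaman and Nonnenmacher on the
Kolmogorov--Sinai entropy of semiclassical measures, on a compact manifold with Anosov
geodesic flow. The proof yields the stronger bound which they conjectured: in any
dimension, the entropy is at least half the averaged sum of the positive Lyapunov
exponents. We apply the three-lines theorem to a Schr\"odinger propagator with complex
damping, and we estimate this propagator by one WKB construction on the universal cover.
\end{abstract}
\maketitle

When the geodesic flow of a compact manifold is chaotic, the high-energy eigenfunctions of
the Laplacian are expected to spread evenly over phase space. Their limiting
distributions, the \emph{semiclassical measures}, are invariant under the flow. If the flow
is ergodic, a subsequence of density one converges to the Liouville measure
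\cite{Sh,Ze,CdV}. In negative curvature, Rudnick and Sarnak conjectured that there is no
other limit \cite{RS}. This was proved for Hecke eigenfunctions on compact congruence
surfaces \cite{Li}, while the analogous statement fails for quantized cat maps
\cite{FNdB}. On Anosov surfaces, semiclassical measures are known to have full support
\cite{DJN}. See \cite{No26} for a recent survey.

Entropy gives constraints which are valid in every dimension. Anantharaman showed that the
semiclassical measures of an Anosov manifold have positive entropy \cite{An}. Anantharaman
and Nonnenmacher found an explicit lower bound, equal to half the maximal entropy in
constant curvature \cite{AN}, and improved it with Koch \cite{AKN}. When the curvature
varies, both bounds lose a term involving the maximal expansion rate, and they can be
negative. It was conjectured in \cite{AN} that this loss can be removed. Rivi\`ere did so
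for surfaces \cite{Ri}.

The proofs in \cite{AN,AKN,Ri}, and the exposition \cite{No10}, combine an entropic
uncertainty principle, a dispersive estimate for refined quantum partitions, and an
approximate subadditivity of quantum entropies. Subadditivity is only available up to the
Ehrenfest time. For this reason the power of $\hbar$ in the dispersive estimate must be
sharp, which calls for very thin energy cutoffs.

Here we add to the Schr\"odinger generator a term $zA$, where $A$ is an observable and $z$
is complex, and we evolve an eigenfunction $\psi$ for a time $t$. The overlap of the result
with $\psi$ is holomorphic in $z$. It is bounded by $1$ on the imaginary axis, and its
derivative at the origin is \emph{exactly} $t\la A\psi,\psi\ra$, however large $t$ is. The
three-lines theorem therefore bounds $\la A\psi,\psi\ra$ by the growth rate of the damped
evolution on the line $\Rea z=1$. We may take $t$ to be a large multiple of $|\log\hbar|$,
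so that fixed powers of $\hbar$ do not matter, and a crude WKB estimate bounds this rate
by a topological pressure. No quantum partition, Egorov theorem, subadditivity or exotic
symbol class is needed.

Both halves of the argument have antecedents. Differentiating an interpolation inequality
at an endpoint goes back to Hirschman \cite{Hi}. It is also how the uncertainty principles
of \cite{MU,AN} are proved, and our Lemma~\ref{l:interp} is a relative of the multivariate
Golden--Thompson inequality of \cite{SBT}. Dispersive estimates at large logarithmic times
were introduced in \cite{An}. They were turned into pressure bounds by Nonnenmacher and
Zworski for open systems \cite{NZ}, and by Schenck for damped waves \cite{Sc}.
Theorem~\ref{t:main} below is a variant of Schenck's estimate. We prove it in full, using
spherical waves on the universal cover in the manner of B\'erard \cite{Be} (see \cite{Moy}
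for a related use of large spheres and pressure). What appears to be new is the
interpolation in the damping parameter, which converts such an estimate into an entropy
bound.

\section{Main result}

Let $M$ be a compact connected\footnote{For disconnected $M$, the only change is to work
in Sections~\ref{s:main} and~\ref{s:geom} on the universal cover of the component
containing the point $y$.} smooth Riemannian manifold without boundary, of dimension
$d\geq2$. Let $g^t$ be the geodesic flow on $\cE=S^*M$, and give $\cE$ the Sasaki metric.
We assume that the flow is Anosov. Thus $T\cE$ is the direct sum of the flow direction and
of two continuous invariant bundles $E^u$, $E^s$ of rank $d-1$, and for some $C,\lambda>0$,
\[
\norm{dg^{-t}|_{E^u}}+\norm{dg^{t}|_{E^s}}\leq Ce^{-\lambda t},\qquad t\geq0 .
\]
Define the continuous function $\varphi^u$ on $\cE$ by
\[
\det\big(dg^t|_{E^u(\rho)}\big)=\exp\int_0^t\varphi^u(g^s\rho)\,ds .
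\]
In the notation of \cite{AN}, $J^u(\rho)=\det(dg^{-1}|_{E^u(g^1\rho)})$ and
$\lambda_{\max}=\lim_{t\to\infty}\frac1t\log\sup_\rho|dg^t_\rho|$. Every invariant
probability measure $\mu$ satisfies
\begin{equation}\label{e:Lambda}
\Big|\int_\cE\log J^u\,d\mu\Big|=\int_\cE\varphi^u\,d\mu\leq(d-1)\lambda_{\max},
\end{equation}
as one sees by integrating $\log\det(dg^t|_{E^u})\leq(d-1)\log|dg^t|$ and dividing by $t$.

Consider a sequence of eigenfunctions
\[
-\hbar^2\Delta\psi_\hbar=\psi_\hbar,\qquad\norm{\psi_\hbar}_{L^2(M)}=1,\qquad\hbar\to0,
\]
such that $\la\Op_\hbar(a)\psi_\hbar,\psi_\hbar\ra\to\int a\,d\mu$ for all
$a\in C_c^\infty(T^*M)$. The limit $\mu$ is called a semiclassical measure. It is a
$g^t$-invariant probability measure on $\cE$ \cite{CdV,Zw}. We write $h_{KS}(\mu)$ for its
Kolmogorov--Sinai entropy with respect to $g^1$.

\begin{thm}\label{t:entropy}
Every semiclassical measure $\mu$ satisfies
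\begin{equation}\label{e:half}
h_{KS}(\mu)\geq\frac12\Big|\int_\cE\log J^u\,d\mu\Big| .
\end{equation}
In particular,
\begin{equation}\label{e:AN}
h_{KS}(\mu)\geq\frac32\Big|\int_\cE\log J^u\,d\mu\Big|-(d-1)\lambda_{\max},
\end{equation}
and $h_{KS}(\mu)\geq\frac{d-1}2$ if $M$ has constant sectional curvature $-1$.
\end{thm}

The last two assertions form the main theorem of \cite{AN}, and \eqref{e:half} is the bound
conjectured there. Inequality \eqref{e:AN} follows from \eqref{e:half} and
\eqref{e:Lambda}, and in curvature $-1$ one has $\int\varphi^u\,d\mu=d-1$. So we only have
to prove \eqref{e:half}. By \eqref{e:Lambda}, it also implies the bound
$h_{KS}(\mu)\geq\int\varphi^u d\mu-\frac{d-1}2\lambda_{\max}$ of \cite{AKN}.

\begin{rem}
Besides textbook analysis and geometry, we quote three classical results, each stated where
it is used. They are the variational principle, together with the upper semicontinuity of
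entropy (\S\ref{s:pressure}); the short-time parametrix, valid on any compact manifold
(\S\ref{s:spherical}); and Klingenberg's theorem (\S\ref{s:jacobi}). No long-time estimate
on the quantum evolution is quoted.
\end{rem}

\begin{rem}\label{r:quasi}
As in \cite{AN}, the theorem extends to normalized quasimodes with
$\norm{(\hbar^2\Delta+1)\psi_\hbar}=o(\hbar/|\log\hbar|)$. This is shown in
\S\ref{s:quasi}.
\end{rem}

\section{Outline of the proof}

\subsection{An interpolation inequality}

The following lemma takes the place of both the uncertainty principle and subadditivity.
Its short proof is in Section~\ref{s:interp}.

\begin{lem}\label{l:interp}
Let $H$ and $A$ be self-adjoint operators on a finite-dimensional Hilbert space, and set
$V_z(t)=\exp\big(t(iH+zA)\big)$. If $\psi$ is a unit vector with $H\psi=0$, then for every
$t>0$,
\[
t\,\la A\psi,\psi\ra\leq\log\sup_{\Rea z=1}\big|e^{z^2}\big|\,\norm{V_z(t)\psi}.
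\]
\end{lem}

The factor $e^{z^2}$ only serves to absorb polynomial growth in $|z|$.

\subsection{Applying the inequality to eigenfunctions}

\subsubsection{The damped propagator}\label{s:damped}
Put
\[
P=\tfrac12(\hbar^2\Delta+1),\qquad\Pi=\mathbf 1_{[-1,1]}(P),\qquad\cH=\Pi L^2(M).
\]
The space $\cH$ is finite-dimensional, it contains $\psi_\hbar$, and $P\psi_\hbar=0$.

Let $a(x,\xi)=\sum_k a_k(x,\xi)$ be a smooth real function on $T^*M$ which is polynomial in
$\xi$, with $a_k$ homogeneous of degree $k$. By the Stone--Weierstrass theorem, the
restrictions of such functions are dense in $C(\cE,\R)$. Choose symmetric differential
operators $A_k$ of order $k$ with principal symbols $a_k$, and set $A=\sum_k\hbar^kA_k$.
Elliptic regularity gives $\norm{A_k\Pi}\leq C\hbar^{-k}$. Hence there is a constant
$\beta$, independent of $\hbar\leq1$, such that
\begin{equation}\label{e:beta}
\norm{A\Pi}\leq\beta,\qquad\norm{\Pi Av}\leq\beta\norm v\quad\text{for }v\in C^\infty(M),
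\end{equation}
the second bound being the adjoint of the first. Moreover
\begin{equation}\label{e:limit}
\la A\psi_\hbar,\psi_\hbar\ra\longrightarrow\int_\cE a\,d\mu .
\end{equation}
Indeed, let $\theta\in C_c^\infty(\R)$ equal $1$ on $[-1,1]$. Then
$\psi_\hbar=\theta(P)\psi_\hbar$, and up to $\cO(\hbar)$ the operator $A\theta(P)$
quantizes a compactly supported symbol equal to $a$ on $\cE$ \cite[Chapter~14]{Zw}.

We will apply Lemma~\ref{l:interp} on $\cH$, with
\[
V_z(t)=\exp\Big(t\big(\tfrac i\hbar P+z\,\Pi A\Pi\big)\Big).
\]
Differentiating $\norm{V_z(t)v}^2$ in $t$ gives the trivial bound
\begin{equation}\label{e:trivial}
\norm{V_z(t)}\leq e^{\beta t|\Rea z|},\qquad t\geq0 .
\end{equation}

\subsubsection{Topological pressure}\label{s:pressure}
A set $S\subset\cE$ is $(t,\delta)$-separated if any two distinct points $\rho,\rho'\in S$
satisfy $\dist(g^s\rho,g^s\rho')>\delta$ for some $s\in[0,t]$. For $\phi\in C(\cE,\R)$, let
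\[
Z(\phi,t,\delta)=\sup_S\sum_{\rho\in S}\exp\int_0^t\phi(g^s\rho)\,ds,\qquad
\Pr(\phi)=\sup_{\delta>0}\,\limsup_{t\to\infty}\frac1t\log Z(\phi,t,\delta),
\]
where $S$ runs over the $(t,\delta)$-separated sets. The pressure $\Pr$ is $1$-Lipschitz
for the uniform norm.

Let $\cM$ be the set of flow-invariant probability measures on $\cE$. The variational
principle states that $\Pr(\phi)=\sup_{\nu\in\cM}\big(h_{KS}(\nu)+\int\phi\,d\nu\big)$
\cite{BR,Wa}. The function $h_{KS}$ is bounded and affine on $\cM$. It is also upper
semicontinuous, since $g^1$ is entropy-expansive \cite{Bo} (or since it is $C^\infty$
\cite{Ne}). These facts imply the standard dual formula
\begin{equation}\label{e:dual}
h_{KS}(\mu)=\inf_{\phi\in C(\cE,\R)}\Big(\Pr(\phi)-\int\phi\,d\mu\Big),\qquad\mu\in\cM ,
\end{equation}
see \cite[Theorem~9.12]{Wa}. To recall why, take $b>h_{KS}(\mu)$ and separate $(\mu,b)$
from the compact convex set $\{(\nu,s):\nu\in\cM,\ 0\leq s\leq h_{KS}(\nu)\}$. This
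produces $\phi$ with $h_{KS}(\nu)+\int\phi\,d\nu\leq b+\int\phi\,d\mu$ for all $\nu\in\cM$,
that is, $\Pr(\phi)-\int\phi\,d\mu\leq b$.

We can now state the main estimate, which is proved in Section~\ref{s:main}.

\begin{thm}\label{t:main}
Let $a$ and $A$ be as in \S\ref{s:damped}, let $p>\Pr(a-\frac12\varphi^u)$, and let $K>0$.
There are constants $C,m$ such that, for small $\hbar$, for $t=K|\log\hbar|$ and for all
$z$ with $\Rea z=1$,
\[
\norm{V_z(t)\psi_\hbar}\leq C\,(t+|z|)^m\,\hbar^{-\frac{d-1}2}\,e^{pt}.
\]
\end{thm}

\subsubsection{End of the proof}\label{s:end}
On the line $\Rea z=1$ we have $|e^{z^2}|(t+|z|)^m\leq Ct^m$ for $t\geq1$. With
$t=K|\log\hbar|$, Lemma~\ref{l:interp} and Theorem~\ref{t:main} therefore give
\[
\la A\psi_\hbar,\psi_\hbar\ra\leq p+\frac{d-1}{2K}+\cO\Big(\frac{\log t}t\Big).
\]
Let $\hbar\to0$, using \eqref{e:limit}. Then let $K\to\infty$, and let $p$ decrease to the
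pressure. We obtain
\begin{equation}\label{e:pressure}
\int a\,d\mu\leq\Pr\big(a-\tfrac12\varphi^u\big).
\end{equation}
By density, \eqref{e:pressure} holds for all $a\in C(\cE,\R)$. Taking
$a=\phi+\frac12\varphi^u$, we find
\[
\frac12\int\varphi^u\,d\mu\leq\Pr(\phi)-\int\phi\,d\mu\qquad\text{for all }\phi\in C(\cE,\R).
\]
By \eqref{e:dual} and \eqref{e:Lambda}, this proves Theorem~\ref{t:entropy}.\qed

\section{The main estimate: proof of Theorem~\ref{t:main}}\label{s:main}

We write $\psi_\hbar$ as a superposition of spherical waves, and evolve each of them on the
universal cover $\tM$, where it develops no caustics. We then return to $M$ with the
triangle inequality. The sum over the sheets of the cover is what produces the pressure.

Throughout this section and the next, $\Rea z=1$. The constants $C,m$ may change from line
to line. They never depend on $t$, $z$, $\hbar$, or on the centre $y$ of the wave.

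\subsection{Decomposition into spherical waves}\label{s:spherical}

We use the following standard form of the short-time parametrix
\cite[Lemma~5.1.3]{So} (see also \cite[\S2]{BS}). For any sufficiently small $r_1>0$, there
exist $r_0\in(0,r_1)$ and a Schwartz function $\chi$ with $\chi(0)=1$ such that
\begin{equation}\label{e:sogge}
\chi\big(\sqrt{-\Delta}-\hbar^{-1}\big)u=\hbar^{-\frac{d-1}2}\int_Mw_y\,u(y)\,dy+R_\hbar u,
\qquad w_y(x)=e^{\frac i\hbar\dist(x,y)}\,b_\hbar(x,y).
\end{equation}
Here $b_\hbar$ is supported in $\{r_0<\dist(x,y)<r_1\}$, each of its derivatives is bounded
uniformly in $\hbar$, and $\norm{R_\hbar}_{L^2\to L^2}=\cO(\hbar^\infty)$. We fix $r_1$ so
that $3r_1$ is less than the injectivity radius of $M$. For $u=\psi_\hbar$, the left side
of \eqref{e:sogge} is $\psi_\hbar$ itself. Our task is thus to bound $V_z(t)\Pi w_y$.

\subsection{Tempered amplitudes}

Lift $y$ to a point of $\tM$, still denoted by $y$, and lift $P$, $A$ and $a$ as well. An
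Anosov manifold has no conjugate points (see \S\ref{s:jacobi}), so
$\exp_y:T_y\tM\to\tM$ is a diffeomorphism and $r=\dist(y,\cdot)$ is smooth away from $y$.
Let $X=\nabla r$ be the radial vector field and $\kappa^s$ its flow. For $x\neq y$, let
$\rho_x\in\cE$ be the initial covector of the geodesic from $y$ to $x$, projected to $M$.
Then $(x,dr(x))$ projects to $g^{r(x)}\rho_x$. The wave will live in the moving shell
\[
D=\{(t,x):\ t\geq0,\ r_0\leq r(x)-t\leq r_1\},
\]
which is a union of characteristics of $\partial_t+X$ issued from $\{t=0\}$.

A smooth tensor field $T(t,x)$ on $D$, possibly depending on $y,z,\hbar$, is
\emph{polynomially bounded} if $|T|\leq C(t+|z|)^m$ for some $C,m$. It is \emph{tempered}
if each covariant derivative $\nabla^kT$ in $x$, $k\geq0$, is polynomially bounded. Tensors
lifted from $M$ are tempered, and so are products and contractions of tempered tensors.
The Anosov property enters through the next proposition, proved in
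Section~\ref{s:geom}.

\begin{prop}\label{p:geom}
\begin{enumerate}
\item[(i)] The form $dr$ is tempered.
\item[(ii)] If $c$ is a smooth function on $D$ such that $c|_{t=0}$ and $(\partial_t+X)c$
are tempered, then $c$ is tempered.
\item[(iii)] Uniformly in $y$ and $(t,x)\in D$,
\[
\int_0^t(\Delta r)(\kappa^{-s}x)\,ds=\int_0^t\varphi^u(g^s\rho_x)\,ds+\cO(1).
\]
\end{enumerate}
\end{prop}

Let $f$ be the solution on $D$ of
\begin{equation}\label{e:f}
(\partial_t+X)f=z\,a(x,dr)-\tfrac12(\Delta r),\qquad f|_{t=0}=0 .
\end{equation}
It is tempered by (i) and (ii). Integrate \eqref{e:f} along characteristics. Since $a$ is
real, $\Rea z=1$ and $r(x)-t$ is bounded, (iii) gives
\begin{equation}\label{e:Ref}
\Rea f(t,x)=\int_0^t\big(a-\tfrac12\varphi^u\big)(g^s\rho_x)\,ds+\cO(1).
\end{equation}

An \emph{amplitude} is a tempered function $c$ on $D$ which vanishes near the two sides
$r-t=r_0$ and $r-t=r_1$. We extend it by zero, and define a smooth function on
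$[0,\infty)\times M$ by
\[
W[c](t,\bar x)=\sum_{x\text{ lift of }\bar x}e^{\frac i\hbar r(x)+f(t,x)}\,c(t,x).
\]

\begin{lem}\label{l:sum}
For every amplitude $c$, one has $\norm{W[c](t)}_{L^2(M)}\leq C(t+|z|)^me^{pt}$.
\end{lem}

\begin{proof}
Fix $t$ and $\bar x$, and let $x,x'$ be lifts of $\bar x$ with $(t,x),(t,x')\in D$. Suppose
that $\dist(g^s\rho_x,g^s\rho_{x'})\leq r_1$ for all $s\in[0,t]$. The geodesics from $y$ to
$x$ and to $x'$ start at the same point, and $r_1$ is less than the injectivity radius. By
continuity they stay $r_1$-close in $\tM$ up to time $t$. Hence $\dist(x,x')\leq3r_1$,
which forces $x=x'$.

The covectors $\rho_x$ which occur in the sum are therefore distinct and
$(t,r_1)$-separated. By \eqref{e:Ref} and the choice of $p$,
\[
|W[c](t,\bar x)|\leq C(t+|z|)^m\,Z\big(a-\tfrac12\varphi^u,t,r_1\big)\leq C(t+|z|)^me^{pt}.
\qedhere
\]
\end{proof}

\subsection{The WKB Ansatz}

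Because $|dr|=1$, we have the exact identities
\[
e^{-\frac i\hbar r}Pe^{\frac i\hbar r}=i\hbar\big(X+\tfrac12(\Delta r)\big)+\tfrac{\hbar^2}2\Delta,
\qquad e^{-\frac i\hbar r}Ae^{\frac i\hbar r}=a(x,dr)+\hbar B .
\]
Here $B$ is a differential operator whose coefficients are polynomials in $\hbar$, in the
covariant derivatives of $dr$, and in tensors lifted from $M$. Using \eqref{e:f}, we deduce
that for every amplitude $c$,
\begin{align}
\big(\partial_t-\tfrac i\hbar P-zA\big)W[c]&=W\big[(\partial_t+X-\hbar Q)c\big],\label{e:conj1}\\
P\,W[c]&=\hbar\,W[Q'c],\label{e:conj2}
\end{align}
where
\[
Q=e^{-f}\big(\tfrac i2\Delta+zB\big)e^{f},\qquad
Q'=e^{-f}\big(iX+\tfrac i2(\Delta r)+\tfrac\hbar2\Delta\big)e^{f}.
\]
Conjugation by $e^f$ replaces $\nabla$ by $\nabla+df$. So $Q$ and $Q'$ are differential
operators in $x$ with tempered coefficients, and they map amplitudes to amplitudes.

Lift $b_\hbar(\cdot,y)$ to the ball of radius $r_1$ around $y\in\tM$, and solve successively
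\[
\begin{aligned}
(\partial_t+X)c_0&=0,&c_0|_{t=0}&=b_\hbar(\cdot,y),\\
(\partial_t+X)c_k&=Qc_{k-1},\qquad&c_k|_{t=0}&=0\qquad(k\geq1).
\end{aligned}
\]
Each $c_k$ is tempered by Proposition~\ref{p:geom}(ii). It is supported on the
characteristics issued from the support of $b_\hbar(\cdot,y)$, so it is an amplitude. Fix an
integer $N\geq1$, and put $c=\sum_{k<N}\hbar^kc_k$ and $v=W[c]$. Then $v(0)=w_y$, and
\eqref{e:conj1}, \eqref{e:conj2} give
\begin{equation}\label{e:errors}
\big(\partial_t-\tfrac i\hbar P-zA\big)v=-\hbar^NW[Qc_{N-1}],\qquad
P^Nv=\hbar^NW[(Q')^Nc].
\end{equation}

\subsection{Comparison with the exact evolution}

Since $\Pi$ commutes with $P$, we have
\[
q:=\big(\partial_t-\tfrac i\hbar P-z\,\Pi A\Pi\big)\Pi v
=\Pi\big(\partial_t-\tfrac i\hbar P-zA\big)v+z\,\Pi A(1-\Pi)v .
\]
The spectral theorem gives $\norm{(1-\Pi)v}\leq\norm{P^Nv}$. By \eqref{e:beta},
\eqref{e:errors} and Lemma~\ref{l:sum}, it follows that
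\[
\norm{q(t)}\leq C\hbar^N(t+|z|)^me^{pt}.
\]
Increase $\beta$ if necessary, so that $\beta\geq p$. Duhamel's formula reads
\[
V_z(t)\Pi w_y=\Pi v(t)-\int_0^tV_z(t-s)\,q(s)\,ds .
\]
We bound the first term by Lemma~\ref{l:sum} and the second by \eqref{e:trivial}:
\[
\norm{V_z(t)\Pi w_y}\leq C(t+|z|)^m\big(e^{pt}+\hbar^Ne^{\beta t}\big),\qquad t\geq0 .
\]
The constants $C,m$ depend on $N$, but $\beta$ does not. Now take $t=K|\log\hbar|$ and
choose $N\geq K(\beta-p)$, so that $\hbar^Ne^{\beta t}\leq e^{pt}$. Apply $V_z(t)\Pi$ to
\eqref{e:sogge} with $u=\psi_\hbar$. Since $\norm{\psi_\hbar}_{L^1}\leq C$, we get
\[
\norm{V_z(t)\psi_\hbar}\leq C\hbar^{-\frac{d-1}2}\sup_y\norm{V_z(t)\Pi w_y}+C\hbar^Ne^{\beta t}
\leq C(t+|z|)^m\hbar^{-\frac{d-1}2}e^{pt}.
\]
This proves Theorem~\ref{t:main}.\qed

\section{The geometry of large spheres: proof of Proposition~\ref{p:geom}}\label{s:geom}

\subsection{Jacobi fields}\label{s:jacobi}

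Let $\pi:\cE\to M$ be the projection and $\cV=\ker d\pi$ the vertical bundle. It has rank
$d-1$ and lies in the kernel of the contact form, which is $E^u\oplus E^s$. Klingenberg's
theorem \cite{Kl} (see also \cite{Eb}) states that if the geodesic flow is Anosov, then $M$
has no conjugate points and $\cV\cap E^u=\cV\cap E^s=\{0\}$ at every point.

For $\zeta\in\cV(\rho)$, let $Y(t)=d\pi\,dg^t\zeta$. These are the normal Jacobi fields
which vanish at $t=0$, and $|dg^t\zeta|^2=|Y(t)|^2+|Y'(t)|^2$. Write $\zeta=\zeta^u+\zeta^s$
with $\zeta^u\in E^u$, $\zeta^s\in E^s$. Since $\cV\cap E^s=\{0\}$, the map
$\zeta\mapsto\zeta^u$ is an isomorphism onto $E^u$. By compactness
$|\zeta^u|\asymp|\zeta|$, where $\asymp$ means that the ratio lies between two positive
constants. We claim that
\begin{equation}\label{e:jacobi}
|Y(t)|\asymp|dg^t\zeta|\asymp|dg^t\zeta^u|\qquad\text{for }t\geq r_0 .
\end{equation}
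For large $t$ this holds because $|dg^t\zeta^s|\leq Ce^{-2\lambda t}|dg^t\zeta^u|$, and
because $d\pi$ is uniformly injective on $E^u$. On a bounded interval $[r_0,t_0]$, all three
quantities are comparable to $|\zeta|$, by compactness and the absence of conjugate points.

Along a geodesic issued from $y$ we have $\nabla_XX=0$ and $\nabla_YX=Y'$. Moreover
$d\kappa^{-s}$ sends $X$ to $X$ and $Y(t)$ to $Y(t-s)$, and
$|dg^{t-s}\zeta^u|\leq C|dg^t\zeta^u|$ for $s\geq0$. So \eqref{e:jacobi} yields
\begin{equation}\label{e:bounded}
|\nabla^2r(x)|\leq C\quad\text{and}\quad|d\kappa^{-s}(x)|\leq C
\qquad\text{whenever }0\leq s\leq r(x)-r_0 .
\end{equation}

Let $\Theta(t,\rho)$ be the Jacobian of $\zeta\mapsto Y(t)$. This is the volume density in
polar coordinates, so $\Delta r=\partial_r\log\Theta$. By \eqref{e:jacobi}, the linear map
$dg^t\zeta^u\mapsto Y(t)$ and its inverse are uniformly bounded. Hence
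$\Theta(t,\rho)\asymp\det(dg^t|_{E^u(\rho)})$ for $t\geq r_0$. For $(t,x)\in D$ we obtain
\[
\int_0^t(\Delta r)(\kappa^{-s}x)\,ds=\log\frac{\Theta(r(x),\rho_x)}{\Theta(r(x)-t,\rho_x)}
=\int_{r(x)-t}^{r(x)}\varphi^u(g^s\rho_x)\,ds+\cO(1).
\]
Since $r(x)-t\in[r_0,r_1]$, this proves (iii).

\subsection{Higher derivatives}

Let $T$ be a covariant tensor field on $D$, and let $\cL_X$ be the Lie derivative.
Integrating $\frac d{ds}(\kappa^{s-t})^*T(s)$ over $[0,t]$ and using \eqref{e:bounded}, we
get
\begin{equation}\label{e:transport}
|T(t,x)|\leq C\,|T(0,\kappa^{-t}x)|+C\int_0^t\big|(\partial_t+\cL_X)T\big|(s,\kappa^{s-t}x)\,ds .
\end{equation}
Thus $T$ is polynomially bounded as soon as $T|_{t=0}$ and $(\partial_t+\cL_X)T$ are.

Next, let $c$ be a function and $k\geq1$, and expand $\nabla^k(Xc)=\nabla^k\la\nabla c,\nabla
r\ra$ by the Leibniz rule. Exchanging two derivatives in $\nabla^jc$ only creates curvature
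terms with at most $j-2$ derivatives of $c$. Up to such terms, the contributions in which
no derivative or exactly one derivative falls on $\nabla r=X$ add up to
\[
(\nabla_X\nabla^kc)(e_1,\dots,e_k)+\sum_{i=1}^k\nabla^kc\,(e_1,\dots,\nabla_{e_i}X,\dots,e_k)
=(\cL_X\nabla^kc)(e_1,\dots,e_k).
\]
Writing $*$ for a linear combination of contractions, we therefore have
\begin{equation}\label{e:leibniz}
\nabla^k(Xc)=\cL_X\nabla^kc+\sum_{j=2}^k\nabla^{k+1-j}c*\nabla^{j+1}r+\cR_k .
\end{equation}
Each term of $\cR_k$ is a contraction of three factors: a covariant derivative (of order
$\geq0$) of the curvature tensor, one of $\nabla r$ and $\nabla^2r$, and some $\nabla^lc$
with $1\leq l<k$.

\emph{Proof of} (i). The tensors $\nabla r$ and $\nabla^2r$ are bounded. Let $k\geq3$, and
take $c=r$ in \eqref{e:leibniz}. The left side vanishes, because $Xr=1$. By symmetry of the
two factors in $\la\nabla r,\nabla r\ra$, the terms $j=k$ and $j=k-1$ give a second copy of
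$\cL_X\nabla^kr$, up to terms of the type $\cR_k$. The terms $2\leq j\leq k-2$ contain no
derivative of $r$ of order $\geq k$. So $\cL_X\nabla^kr$ is a polynomial in
$\nabla r,\dots,\nabla^{k-1}r$ and in tensors lifted from $M$. On $\{r_0\leq r\leq r_1\}$,
the tensor $\nabla^kr$ is bounded uniformly in $y$, by compactness of $M$. By
\eqref{e:transport} and induction on $k$, every $\nabla^kr$ is polynomially bounded.

\emph{Proof of} (ii). By \eqref{e:leibniz} and (i), the difference
\[
(\partial_t+\cL_X)\nabla^kc-\nabla^k(\partial_t+X)c
\]
is a linear expression in the $\nabla^lc$, $l<k$, with tempered coefficients. It vanishes
for $k=0$. By \eqref{e:transport} and induction on $k$, every $\nabla^kc$ is polynomially
bounded.\qed

\section{Complex interpolation: proof of Lemma~\ref{l:interp}}\label{s:interp}

\subsection{The three-lines argument}

Fix $t>0$, let $L=\sup_{\Rea z=1}|e^{z^2}|\,\norm{V_z(t)\psi}$, and consider the entire
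function
\[
F(z)=e^{z^2}\la V_z(t)\psi,\psi\ra .
\]
As in \eqref{e:trivial}, $\norm{V_z(t)}\leq e^{t\norm A|\Rea z|}$. So $F$ is bounded on the
strip $0\leq\Rea z\leq1$, with $|F|\leq1$ on its left edge and $|F|\leq L$ on its right
edge. Hadamard's three-lines theorem gives
\begin{equation}\label{e:three}
|F(x)|\leq L^x,\qquad0\leq x\leq1 .
\end{equation}
Since $H\psi=0$, we have $F(0)=1$ and, by Duhamel's formula,
\begin{equation}\label{e:derivative}
F'(0)=\int_0^t\la Ae^{isH}\psi,e^{-i(t-s)H}\psi\ra\,ds=t\,\la A\psi,\psi\ra .
\end{equation}
The inequality $\Rea F(x)\leq L^x$ is an equality at $x=0$. Comparing the right derivatives
there, we find $t\la A\psi,\psi\ra\leq\log L$.\qed

\subsection{Quasimodes}\label{s:quasi}

We finally justify Remark~\ref{r:quasi}. Suppose only that
$\norm{P\psi_\hbar}=o(\hbar/|\log\hbar|)$, and let $\psi$ be the normalization of
$\Pi\chi(\sqrt{-\Delta}-\hbar^{-1})\psi_\hbar$. The spectral theorem gives
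\[
\norm{\psi-\psi_\hbar}\leq C\hbar^{-1}\norm{P\psi_\hbar}=o(1),\qquad
\norm{P\psi}\leq C\norm{P\psi_\hbar}.
\]
Thus \eqref{e:limit} holds for $\psi$. So does Theorem~\ref{t:main}, whose proof only used
the representation \eqref{e:sogge}. Define $F$ and $L$ as above, with $H=P/\hbar$, with
$\Pi A\Pi$ in place of $A$, and with $t=K|\log\hbar|$. Then \eqref{e:three} remains valid, and
$\limsup t^{-1}\log L\leq p+\frac{d-1}{2K}$.

We have $e^{isH}\psi=\psi+o(1)$ uniformly for $|s|\leq t$. Hence $F(0)\to1$, and the first
equality in \eqref{e:derivative} gives $F'(0)/t\to\int a\,d\mu$. Since $F$ is uniformly
bounded on the disc $|z|\leq2/t$, Cauchy's estimates give
$F(\eta/t)=F(0)+\eta F'(0)/t+\cO(\eta^2)$ for $0<\eta\leq1$. Letting $\hbar\to0$ in
\eqref{e:three} at $x=\eta/t$, we obtain
\[
1+\eta\int a\,d\mu-C\eta^2\leq\exp\Big(\eta\Big(p+\frac{d-1}{2K}\Big)\Big).
\]
As $\eta\to0$ this gives $\int a\,d\mu\leq p+\frac{d-1}{2K}$, and we conclude as in
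\S\ref{s:end}.

\end{document}
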